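\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\fQ}{\mathfrak{Q}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Hybrid subconvexity for $\GL_n\times\GL_n$]{Hybrid subconvexity for $\GL_n\times\GL_n$ in the whole range of the second moment method}
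\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\geq2$, and let $\pi,\sigma$ be cuspidal automorphic representations of $\GL_n$ over $\Q$ with coprime conductors $M\geq N$. We prove that $L(\frac12+it,\pi\times\tilde\sigma)$ satisfies a subconvex bound whenever $N\geq M^{1-2/n+\eta}$. Nothing is assumed about the ramified local components, the central characters or the factorization of the conductors. This is exactly the range in which the Lindel\"of bound on average for the second moment would give subconvexity. The two conductors may also share a square-free factor. The proof rests on a bilinear inequality for homogeneous functions to two coprime moduli.
\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

\subsection{Introduction}
An automorphic $L$-function of conductor $\fQ$ is $O(\fQ^{1/4+\epsilon})$ at a fixed point of the critical line. The subconvexity problem asks for an exponent below $1/4$. We consider it for Rankin--Selberg $L$-functions when the levels of both factors grow.

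For $\GL_2\times\GL_2$ with one form fixed, the level aspect was settled by Kowalski--Michel--VanderKam \cite{KMV}, Michel \cite{Mic}, Harcos--Michel \cite{HaM} and Michel--Venkatesh \cite{MV}; see \cite{HY,Ya} for recent exponents. Holowinsky and Munshi \cite{HM} observed that when the forms have coprime levels $M>N$, the second moment over the larger level can beat convexity without an amplifier. They carried this out for $N$ up to a small power of $M$. Ye \cite{Ye} extended it to all coprime square-free $N<M$. Hu, Michel and Nelson \cite{HMN} later allowed joint ramification. For trivial central characters they save a power of the ratio between the Rankin--Selberg conductor and an adjoint conductor.

In higher rank, the results of Nelson \cite{N} and Hu--Nelson \cite{HN} require all local parameters to be large together. A form of prime conductor on $\GL_n$ is at the other extreme, since almost all of its local parameters are unramified. For such forms Kumar, Munshi and Singh \cite{KMS} obtained a hybrid bound on $\GL_3\times\GL_2$ in a range of the two levels.

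There is a natural limit to what the idea of Holowinsky and Munshi can give on $\GL_n\times\GL_n$. Convexity reads $|L|^2\ll(MN)^{n/2+\epsilon}$, while the family of conductor $M$, with given central character and bounded archimedean parameters, has about $M^{n-1}$ members. So the best possible bound for the second moment yields subconvexity precisely when
\[
M^{1-2/n}<N\leq M .
\]
For $n=2$ this is the range of Ye's second moment theorem. We prove subconvexity in this range for every $n$.

\subsection{Main Results}
Cuspidal representations are unitary. Implied constants may depend on $n$, on $\epsilon$, and on an upper bound for $|t|$ and for the archimedean conductors.

\begin{thm}\label{main}
Let $n\geq2$. Let $D,M,N$ be pairwise coprime positive integers with $D$ square-free, $M>1$ and $M^{1-2/n}\leq N\leq M$. Let $\pi,\sigma$ be cuspidal automorphic representations of $\GL_n(\A_\Q)$ of conductors $DM$ and $DN$, whose central characters agree on $\Z_p^\times$ for every $p\mid D$. Then $\pi\times\tilde\sigma$ has conductor $\fQ=D^{2n-2}(MN)^n$, and
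\[
L(\tfrac12+it,\pi\times\tilde\sigma)\ll \fQ^{\frac14+\epsilon}\Big(\frac{N^n}{M^{n-2}}\Big)^{-\delta},\qquad \delta=\frac1{960n^3}.
\]
\end{thm}

For $D=1$ there is no local hypothesis at all. If moreover $M\asymp N$, the bound is $\fQ^{1/4-\delta/n+\epsilon}$.

For square-free conductors we may take $D$ to be their greatest common divisor. This gives a bound of the shape found in \cite{HMN} for $n=2$, but with the larger of the two adjoint conductors.

\begin{cor}\label{corsq}
Let $\pi,\sigma$ have trivial central characters and distinct square-free conductors, not necessarily coprime. Suppose that
\[
\mathfrak R=\frac{\fQ(\pi\times\tilde\sigma)}{\max\{\fQ(\pi\times\tilde\pi),\fQ(\sigma\times\tilde\sigma)\}}\geq1 .
\]
Then $L(\frac12+it,\pi\times\tilde\sigma)\ll\fQ(\pi\times\tilde\sigma)^{1/4+\epsilon}\,\mathfrak R^{-\delta}$.
\end{cor}

By Newton and Thorne \cite{NT}, the $k$-th symmetric power of a holomorphic newform of square-free level $M>1$ and trivial nebentypus is cuspidal, of conductor $M^k$. So the theorem applies to symmetric powers of the pairs of holomorphic forms in \cite{Ye}.

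\begin{cor}
Fix $k\geq1$ and $\eta>0$. Let $f,g$ be holomorphic newforms of bounded weight, trivial nebentypus and coprime square-free levels $M,N>1$ with $M^{\frac{k-1}{k+1}+\eta}\leq N\leq M$. Then
\[
L(\tfrac12+it,\Sym^kf\times\Sym^kg)\ll(MN)^{\frac{k(k+1)}4-\delta'}
\]
for some $\delta'=\delta'(k,\eta)>0$.
\end{cor}

\begin{rem}
We have not tried to optimize $\delta$. The theorem says nothing when $N<M^{1-2/n}$, and it gives no saving when $\sigma$ is fixed or when the two conductors are equal. We bound individual values and do not claim a bound for the full second moment.
\end{rem}

The main work is an inequality in which no automorphic form appears. Let $\Lambda\subset\R^n$ be a lattice of covolume $1$, with dual $\Lambda^*$. Call $f:\Lambda/q\Lambda\to\mathbb C$ \emph{homogeneous modulo $q$} if it vanishes on $p\Lambda$ for each prime $p\mid q$, and if there is a Dirichlet character $\chi$ with $f(\mu x)=\chi(\mu)f(x)$ for all $\mu\in(\Z/q)^\times$. Put
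\[
\|f\|^2=\frac1{q^{n}}\sum_{x}|f(x)|^2,\qquad \hat f(y)=\frac1{q^{n}}\sum_xf(x)e\Big(-\frac{x\cdot y}q\Big)\quad(y\in\Lambda^*/q\Lambda^*),
\]
where $e(z)=e^{2\pi iz}$. Both $|f|$ and $|\hat f|$ are invariant under $(\Z/q)^\times$.

\begin{thm}\label{bilinear}
Let $n\geq2$, let $N\leq M$ be coprime, and suppose that $\Xi=N^{n/2}M^{1-n/2}\geq1$. Put $\tau=\Xi^{1/(240n^3)}$. Let $(\Lambda,\alpha,\beta)$ be a random triple, where $\Lambda$ has covolume $1$ and $\alpha,\beta$ are homogeneous modulo $M,N$ respectively. Assume that $\E\|\alpha\|^2\leq1$ and $\E\|\beta\|^2\leq1$, and that for all $0<X\leq(MN)^2$ and $d\mid N$,
\begin{align}
\E\sum_{0<|u|\leq X}|\alpha(u)|^2&\leq X^n,\label{H1}\\
\E\sum_{0<|u|\leq X}\Big(\frac dN\Big)^n\sum_{\substack{x\in\Lambda/N\Lambda\\ x\equiv u\ (d)}}|\beta(x)|^2&\leq X^n,\label{H2}\\
\E\sum_{0<|u|\leq X}\ \sum_{y}\gcd(u\cdot y,N)\,|\hat\beta(y)|^2&\leq X^n,\label{H3}
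\end{align}
where $u$ runs over $\Lambda$. Let $\Phi$ be smooth and supported in the unit ball. Then for $r>0$ with $r^n\leq\tau(MN)^{n/2}$,
\[
\cS(r):=\E\sum_{0\neq v\in\Lambda}\Phi\Big(\frac vr\Big)\alpha(v)\overline{\beta(v)}\ll_{\Phi}\frac{(MN)^{n/2+\epsilon}}{\tau}.
\]
\end{thm}

\begin{rem}
By \eqref{H1} and the case $d=N$ of \eqref{H2}, we have the trivial bound
\begin{equation}\label{trivial}
\cS(r)\ll r^n .
\end{equation}
The theorem improves on it near $r=\sqrt{MN}$, where Poisson summation returns a sum of the same length. Hypothesis \eqref{H3} says that $\hat\beta$ does not concentrate on hyperplanes of small height.
\end{rem}

\begin{rem}
Several ingredients have precedents. Removing one form from a period by the Cauchy--Schwarz inequality is the method of Venkatesh \cite{V}; see also Jana \cite{Ja} for $\GL_n\times\GL_n$. Mirabolic Eisenstein series are used to rule out concentration of mass in \cite{ELMV}. Our average over small primes is in the spirit of K\'atai's orthogonality criterion \cite{Ka}. Lemma~\ref{ambiguity} is related to the estimate of Kurlberg and Rudnick \cite{KR} for quantized toral automorphisms, and it uses a count of Kloosterman \cite{Kl}.
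\end{rem}

\subsection{The Structure of this Paper}
Section~\ref{prelim} recalls the facts we need on newvectors, zeta integrals and lattices, and states a mean value bound for cusp forms. Section~\ref{deduction} derives Theorem~\ref{main} from Theorem~\ref{bilinear}. The proof of Theorem~\ref{bilinear} is outlined in Section~\ref{sketch} and given in Section~\ref{proof}, apart from two lemmas proved in Section~\ref{lemmas}. Section~\ref{meanproof} proves the mean value bound.

\section{Preliminaries}\label{prelim}

We write $X\lesssim Y$ for $X\ll(DMN)^\epsilon Y$, with $D=1$ in Sections~\ref{proof} and \ref{lemmas}. The symbol $\avg$ denotes a finite average, and $\bar\mu$ is the inverse of a residue class $\mu$.

\subsection{Automorphic Forms and Normalizations}
Let $G=\GL_n$, let $U_n$ be its upper unipotent subgroup, and let $e_n=(0,\dots,0,1)$. Vectors are rows. After a bounded shift of $t$, we may assume that central characters are trivial on $\R_{>0}$. Whittaker models are taken with respect to the standard character of $\A/\Q$. The groups $K_p=G(\Z_p)$ and $U_n(\Z_p)$ have volume $1$.

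Give $[G]=G(\Q)\backslash G(\A)^1$ its probability measure. To $g\in[G]$ attach the lattice
\[
\Lambda_g=\{vg_\infty:\ v\in\Q^n,\ vg_f\in\hat\Z^n\},
\]
of covolume $1$. The map $vg_\infty\mapsto vg_f$ identifies $\Lambda_g/q\Lambda_g$ with $(\Z/q)^n$. The dual of $\Lambda_g$ is $\Lambda_{{}^tg^{-1}}$, and the pairing between the two becomes the standard pairing modulo $q$.

For a generic irreducible unitary representation $\pi_p$, the norm
\begin{equation}\label{norm}
\|W\|^2=\int_{U_{n-1}\backslash\GL_{n-1}(\Q_p)}|W(\diag(h,1))|^2\,dh
\end{equation}
on its Whittaker model is $G(\Q_p)$-invariant, by Bernstein \cite{Be}. At any place put $W^*(g)=\overline{W(w\,{}^tg^{-1})}$, where $w$ is the antidiagonal permutation matrix. This is an antilinear involution of the Whittaker model which carries the action of $g$ to that of ${}^tg^{-1}$. It therefore multiplies the norm \eqref{norm} by a constant whose square is $1$, so $\|W^*\|=\|W\|$.

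Let $K_1(p^c)=\{k\in K_p:e_nk\equiv e_n\ (p^c)\}$. If $\pi_p$ has conductor $p^c$, it has a $K_1(p^c)$-fixed vector $W_p^0$ with $W_p^0(1)=1$, and if $c\geq1$ it has no nonzero vector fixed by $K_1(p^{c-1})$ \cite{JPSS}. Write $L(s,\pi_p)=\prod_{i=1}^n(1-a_ip^{-s})^{-1}$, where some $a_i$ is zero if $c\geq1$. By Shintani's formula and its extension in \cite{Ma,Mi}, for $\nu\in\Z^{n-1}$ we have
\begin{equation}\label{shintani}
W^0_p(\diag(p^\nu,1))=\delta_B^{1/2}(\diag(p^\nu,1))\,s_\nu(a_1,\dots,a_n)
\end{equation}
if $\nu_1\geq\dots\geq\nu_{n-1}\geq0$, and the value is $0$ otherwise. Here $\delta_B$ is the modulus character of the Borel subgroup and $s_\nu$ is the Schur polynomial.

The local exponents of a cuspidal representation are at most $\frac12-\frac1{n^2+1}$ at every place \cite{LRS,MS}. With \eqref{shintani}, this gives $\|W_p^0\|\ll_n1$.

\subsection{Rankin--Selberg Convolution and $L$-functions}
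At each place put
\[
Z(s,W,W',\Phi)=\int_{U_n\backslash G}W(g)\overline{W'(g)}\,\Phi(e_ng)|\det g|^s\,dg .
\]
Let $\varphi,\varphi'$ be cusp forms with Whittaker functions $\prod_v W_v$ and $\prod_v W'_v$, and let $\Phi=\prod_v\Phi_v$ be a Schwartz function on $\A^n$. Unfolding \cite{JS} gives, for $\Re s>1$,
\begin{multline}\label{unfold}
\int_0^\infty\!\int_{[G]}\varphi(g)\overline{\varphi'(g)}\sum_{0\neq x\in\Q^n}\Phi_\infty\Big(\frac{xg_\infty}r\Big)\Phi_f(xg_f)\,dg\,\frac{dr}{r^{ns+1}}\\
=c_n\prod_vZ(s,W_v,W'_v,\Phi_v),
\end{multline}
where $c_n>0$ depends only on $n$. Unramified data give the local $L$-factor. At a finite place the Iwasawa decomposition reads
\begin{equation}\label{iwasawa}
\int_{U_n\backslash G}F=\int_{K_p}\int_{\Q_p^\times}\int_{U_{n-1}\backslash\GL_{n-1}}F(z\diag(h,1)k)\,\frac{dh}{|\det h|}\,d^\times z\,dk .
\end{equation}

\begin{lem}\label{local}
Let $\pi,\sigma$ be as in Theorem~\ref{main}, with newvectors $W^0_p,W'^0_p$.
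\begin{enumerate}
\item Let $p^c\,\|\,MN$ with $c\geq1$, and let $\Phi_p$ be the indicator function of $e_n+p^c\Z_p^n$. Then
\[
Z(s,W_p^0,W_p'^0,\Phi_p)=[K_p:K_1(p^c)]^{-1}L(s,\pi_p\times\tilde\sigma_p).
\]
The conductor of $\pi_p\times\tilde\sigma_p$ is $p^{nc}$.
\item Let $p\mid D$, and let $\Phi_p$ be the indicator function of $(p\Z_p)^{n-1}\times\Z_p^\times$. Then
\[
Z(s,W_p^0,W_p'^0,\Phi_p)=\frac{p-1}{p^n-1}(1-u_pp^{-s})L(s,\pi_p\times\tilde\sigma_p)
\]
with $|u_p|=1$. The conductor of $\pi_p\times\tilde\sigma_p$ is $p^{2n-2}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $b_j$ be the parameters of $L(s,\sigma_p)$. In both cases the integrand is right invariant under the group $\{k\in K_p:\Phi_p(e_nk)=1\}$; in the second case this uses the hypothesis on central characters. By \eqref{iwasawa}, \eqref{shintani} and Cauchy's identity, the integral is the volume of this group times
\[
\sum_{\nu_1\geq\dots\geq\nu_{n-1}\geq0}s_\nu(a)s_\nu(\bar b)p^{-|\nu|s}=\prod_{i,j}(1-a_i\bar b_jp^{-s})^{-1}.
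\]
Partitions with $n$ parts contribute nothing to Cauchy's identity, because some $a_i$ or $b_j$ vanishes. In the first case one representation is unramified, and the claims follow.

A parameter of conductor $p$ is a sum of unramified characters and one further summand. That summand is either a character of conductor $p$ or an unramified twist of the two-dimensional Steinberg parameter. It is unitary, since the parameter is isomorphic to its conjugate dual. The hypothesis on central characters shows that the summands of $\pi_p$ and $\sigma_p$ differ by an unramified unitary twist. Let $u_p$ be the value of this twist at $p$. The pair of summands has $L$-factor
\[
(1-u_pp^{-s})^{-1}\qquad\text{or}\qquad(1-u_pp^{-s})^{-1}(1-u_pp^{-s-1})^{-1},
\]
and in each case $(1-u_pp^{-s})^{-1}$ is the only factor missing from the product above. The conductor exponent is $2(n-1)$ or $2+2(n-2)$ respectively.
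\end{proof}

The same computation gives $\fQ(\pi\times\tilde\pi)=(DM)^{2n-2}$ when $DM$ is square-free. So $\mathfrak R=N^n/M^{n-2}$, and Corollary~\ref{corsq} follows from Theorem~\ref{main}.

\begin{lem}\label{arch}
There is a finite set of smooth functions supported in the unit ball, depending only on our bound for $|t|$ and the archimedean conductors, with the following property. Given $\pi,\sigma,t$, we can choose $\Phi$ in this set and smooth Whittaker functions $W_\infty,W'_\infty$ of $\pi_\infty,\sigma_\infty$ such that
\begin{enumerate}
\item $Z(s,W_\infty,W'_\infty,\Phi)/L(s,\pi_\infty\times\tilde\sigma_\infty)$ is entire, and has absolute value $\gg1$ at $s=\frac12+it$;
\item $Z(1+\epsilon,W,W,e^{-|\cdot|^2})\ll1$ for $W=W_\infty,\ W'_\infty,\ W_\infty^*,\ W_\infty'^*$.
\end{enumerate}
\end{lem}

\begin{proof}
Each of $\pi_\infty,\sigma_\infty$ is induced from one of finitely many discrete series of a Levi subgroup, twisted by an unramified parameter. By \cite{MS} this parameter lies in a compact set on which the induced representation is irreducible. We use Jacquet integrals of sections whose restrictions to $\mathrm O(n)$ do not depend on the parameter. This class is stable under $W\mapsto\overline W$ and $W\mapsto W^*$.

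By \cite[\S2]{J}, the quotient of a zeta integral by the $L$-factor is entire in $s$, continuous jointly in $s$ and the parameters, and continuous in the Schwartz function $\Phi$. At any given point it is nonzero for some choice of data. By density and a rescaling we may take $\Phi$ to be supported in the unit ball. By compactness, finitely many choices of sections and of $\Phi$ suffice for (1). Part (2) follows from the same continuity, since the relevant $L$-factors are bounded at $1+\epsilon$.
\end{proof}

The next bound says that, against the mass of a cusp form, the expected number of lattice points in a ball is essentially no larger than it is for Haar measure.

\begin{pro}\label{mean}
Let $Q=D^2MN$. Let $\varphi\in\pi$ have Whittaker function $W_\infty\otimes W_Q\otimes\bigotimes_{p\nmid Q}W_p^0$, where $W_\infty$ is as in Lemma~\ref{arch} and $W_Q$ is fixed by the principal congruence subgroup of level $Q$. Then for $\mathcal E\subset(\Z/Q)^n$ and $X>0$,
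\begin{multline*}
\int_{[G]}|\varphi(g)|^2\,\#\{u\in\Lambda_g:\ 0<|u|\leq X,\ u\bmod Q\in\mathcal E\}\,dg\\
\lesssim X^n(1+X)^\epsilon\,\frac{|\mathcal E|}{Q^n}\,\|W_Q\|^2 .
\end{multline*}
The same holds with $\Lambda_g^*$ in place of $\Lambda_g$, and with $\sigma,W'_\infty$ in place of $\pi,W_\infty$.
\end{pro}

\subsection{Counting Lattice Points}
Let $\fm_1\leq\dots\leq\fm_n$ be the successive minima of a lattice $\Lambda$ of covolume $1$. Recall that $\prod\fm_i\asymp1$, that $\fm_i(\Lambda^*)\asymp1/\fm_{n+1-i}(\Lambda)$, and that any ball of radius $X$ contains $O(\prod(1+X/\fm_i))$ points of $\Lambda$. This gives the following.

\begin{lem}\label{points}
If $\fm_1\leq1\leq X$, then a ball of radius $X$ contains $O(X^n\fm_1^{1-n})$ points of $\Lambda$. If $H\geq1$ and $\fm_1\geq1/H$, then a ball of any radius $X$ contains $O(H^n(1+X)^n)$ points of $\Lambda$, and the same holds for $\Lambda^*$.
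\end{lem}

\section{The Deduction of Theorem \ref{main} from Theorem \ref{bilinear}}\label{deduction}

Put $B=\sqrt{MN}$. Fix $d_0\mid D$, and let $h=\diag(D,\dots,D,d_0)\in\prod_{p\mid D}G(\Q_p)$. Let $\varphi\in\pi$ and $\varphi'\in\sigma$ be the right translates by $h$ of the forms with Whittaker functions $W_\infty\otimes\bigotimes_pW_p^0$ and $W'_\infty\otimes\bigotimes_pW_p'^0$.

For primitive $x\in(\Z/M)^n$, choose $k_x\in\prod_{p\mid M}K_p$ with $xk_x\equiv e_n$, and put $\varphi_x=\pi(k_x)\varphi$. This does not depend on the choice of $k_x$. For imprimitive $x$ put $\varphi_x=0$. Then $\pi(k)\varphi_x=\varphi_{xk^{-1}}$ for $k\in\prod_{p\mid M}K_p$. Define $\varphi'_x$ for $x\in(\Z/N)^n$ in the same way. For $g\in[G]$ chosen at random, set
\[
\Lambda=\Lambda_g,\qquad\alpha(x)=\varphi_x(g),\qquad\beta(x)=\varphi'_x(g).
\]
These functions are homogeneous because $\pi$ and $\sigma$ have central characters.

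\subsection*{The hypotheses}
All the forms $\varphi_x,\varphi'_x$ are of the type allowed in Proposition~\ref{mean}, with $\|W_Q\|\lesssim1$. Every lattice of covolume $1$ has a nonzero vector of length at most $\sqrt n$, so the proposition gives $\E\|\alpha\|^2\lesssim1$ and $\E\|\beta\|^2\lesssim1$. Apply it next to $\varphi'_x$ and the set $\{u\equiv x\ (d)\}$, of density $d^{-n}$, and sum over $x$. This gives \eqref{H2} with $\lesssim$ in place of $\leq$. The proof of \eqref{H1} is the same.

We have $\hat\beta(y)=\hat\varphi'_y(g)$, where $\hat\varphi'_y=N^{-n}\sum_xe(-x\cdot y/N)\varphi'_x$. By Parseval's identity, the local components $\hat W_{y,Q}$ of these forms satisfy
\[
\sum_y\|\hat W_{y,Q}\|^2\lesssim1 .
\]
Moreover $\hat\varphi'_y=0$ unless $y$ is primitive. Indeed, let $p^c\,\|\,N$ with $c\geq1$. The sum of $\varphi'_x$ over a class modulo $N/p$ either has no nonzero term or is fixed by a conjugate of $K_1(p^{c-1})$. In both cases it vanishes. For primitive $y$ and $d\mid N$, the set $\{u:d\mid u\cdot y\}$ has density $1/d$. Since $\gcd(u\cdot y,N)$ is at most the sum of the divisors $d$ of $N$ dividing $u\cdot y$, Proposition~\ref{mean} gives \eqref{H3} with $\lesssim$.

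So Theorem~\ref{bilinear} applies once $\alpha$ and $\beta$ are divided by a constant of size $O((DMN)^\epsilon)$. In the same way, the dual case of Proposition~\ref{mean} gives
\begin{equation}\label{H4}
\E\sum_{\substack{\xi\in\Lambda^*\\0<|\xi|\leq X}}\big(M^n|\hat\alpha(\xi)|^2+N^n|\hat\beta(\xi)|^2\big)\lesssim X^n(1+X)^\epsilon .
\end{equation}

\subsection*{The Mellin transform}
Take $\Phi$ from Lemma~\ref{arch}. Since $M>1$, we have $\alpha(0)=\hat\alpha(0)=0$. Poisson summation gives
\[
\cS(r)=r^n\,\E\sum_{0\neq\xi\in\Lambda^*}\hat\Phi\Big(-\frac{r\xi}{MN}\Big)\hat\alpha(\bar N\xi)\overline{\hat\beta(-\bar M\xi)} .
\]
By \eqref{H4} and the rapid decay of $\hat\Phi$, this is $\lesssim B^n$ for $r\geq1$. Together with \eqref{trivial} and Theorem~\ref{bilinear}, we obtain
\[
\cS(r)\lesssim\begin{cases}r^n,&r^n\leq B^n/\tau,\\ B^n/\tau,&B^n/\tau\leq r^n\leq B^n\tau,\\ B^n,&r^n\geq B^n\tau.\end{cases}
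\]
By cuspidality $\cS(r)$ decays rapidly as $r\to0$. Hence
\[
I_{d_0}(s)=\int_0^\infty\cS(r)\,\frac{dr}{r^{ns+1}}
\]
is holomorphic for $\Re s>0$, and
\begin{equation}\label{Ibound}
I_{d_0}(\tfrac12+it)\lesssim B^{n/2}\tau^{-1/2}.
\end{equation}

Now split the sum in $\cS(r)$ into classes modulo $MN$ and apply \eqref{unfold}. At $p^c\,\|\,MN$ there are $[K_p:K_1(p^c)]$ primitive classes. A change of variable by $k_x$ turns the contribution of each into the integral of Lemma~\ref{local}(1). At the primes dividing $D$, translation by $h$ has the same effect as replacing $\prod\Z_p^n$ by $(\prod\Z_p^n)h$ and multiplying by $(D^{n-1}d_0)^s$. The sum over $d_0\mid D$ of $\mu(d_0)$ times the indicator function of $(\prod\Z_p^n)h$ is the product of the functions in Lemma~\ref{local}(2). Therefore
\[
\sum_{d_0\mid D}\frac{\mu(d_0)I_{d_0}(s)}{(D^{n-1}d_0)^{s}}=c_nZ(s,W_\infty,W'_\infty,\Phi)L(s,\pi\times\tilde\sigma)\prod_{p\mid D}\frac{(p-1)(1-u_pp^{-s})}{p^n-1}.
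\]
This continues analytically to $\Re s>0$. At $s=\frac12+it$ we use \eqref{Ibound}, Lemma~\ref{arch}(1), and the fact that the reciprocal of the archimedean $L$-factor is bounded. We find
\[
L(\tfrac12+it,\pi\times\tilde\sigma)\lesssim D^{\frac{n-1}2}(MN)^{\frac n4}\tau^{-\frac12}=\fQ^{\frac14}\Big(\frac{N^n}{M^{n-2}}\Big)^{-\delta},
\]
which is Theorem~\ref{main}.\qed

\section{A Sketch of the Proof of Theorem \ref{bilinear}}\label{sketch}

Nothing in this section is used later. Suppose that $M,N$ are prime, $\Lambda=\Z^n$ and $r=\sqrt{MN}$.

Up to a character, $\alpha$ is a function on the $M^{n-1}$ lines modulo $M$. A typical line meets the ball of radius $r$ in $\Xi$ points, so for $\Xi>1$ we can afford to remove $\alpha$ by the Cauchy--Schwarz inequality. This is where the range of the theorem comes from. It leaves, for each $\lambda$ modulo $M$, the sum
\[
R(\lambda)=\sum_{\substack{v'\equiv\lambda v\ (M)\\|v|,|v'|\leq r}}\beta(v)\overline{\beta(v')},
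\]
in which any power saving is enough.

Whatever the ratio of $M$ to $N$, this sum typically has about $N^n$ terms. Both $v$ and $v'$ cover $(\Z/N)^n$ about once. So $R(\lambda)$ compares $\beta$ with $\beta\circ\phi$, where $\phi$ is roughly a permutation of $(\Z/N)^n$. The map $\phi$ is additive apart from carries, and we exploit these carries. If $\beta\circ\phi$ were close to $\beta$, it would be homogeneous. Multiplication by a small prime commutes with $\phi$ only up to one of a few carries $m$. So $\beta$ would correlate with a twisted translate of itself,
\[
x\mapsto e(\xi\cdot x/N)\,\beta(x+m).
\]

By homogeneity this correlation is the same at $(\mu\xi,\bar\mu m)$ for every $\mu$. Differences of points on a hyperbola fill the plane, and it follows that $\hat\beta$ concentrates on the hyperplane $m\cdot y=0$. As $\lambda$ varies, $m$ moves in a pencil spanned by two short vectors. So $\hat\beta$ concentrates on a hyperplane of small height, contrary to \eqref{H3}.

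\section{The Proof of Theorem \ref{bilinear}}\label{proof}

Note that $\Xi\leq N$. By \eqref{trivial} we may assume that $N$ is large in terms of $n$, so that in particular $\beta(0)=0$. For the same reason we may assume that
\[
B/T\leq r\leq BT,\qquad\text{where }B=\sqrt{MN},\quad T=\tau^{1/n}.
\]
We use the parameters
\[
H=\tau^4,\qquad A=H^n,\qquad\Delta=\tau^{2n+2},\qquad A_1=A^2\Delta^{2n},\qquad P=N^{1/(10n)}.
\]
Since $8n^2+24n+11\leq24n^2$ for $n\geq2$, they satisfy
\begin{equation}\label{params}
\Delta^2=A\tau^4\leq\Xi,\qquad A_1^2\tau^{11}\leq\tau^{24n^2}\leq P,\qquad P^{2n+1}\leq N^{1/4}.
\end{equation}

\subsection{Step 1. Removing lattices with a short vector}
Suppose that $\fm_1(\Lambda)\leq1$. By Lemma~\ref{points}, a class modulo $N$ contains $O((BT/N)^n\fm_1^{1-n})$ vectors of length at most $BT$. Hence
\[
\sum_{|v|\leq BT}|\beta(v)|^2\ll(BT)^n\fm_1^{1-n}\|\beta\|^2 .
\]
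By \eqref{H2} with $d=1$, we have $\E\,1_{\fm_1\leq X}\|\beta\|^2\leq X^n$. Summing over dyadic $X\leq1/H$ gives
\[
\E\,1_{\fm_1<1/H}\sum_{|v|\leq BT}|\beta(v)|^2\ll(BT)^n/H .
\]
By \eqref{H1} and the Cauchy--Schwarz inequality, the event $\fm_1<1/H$ contributes $O((BT)^nH^{-1/2})=O(B^n/\tau)$ to $\cS(r)$.

From now on $\E'$ denotes the expectation restricted to the event $\fm_1\geq1/H$, and $\cS'$ is the corresponding part of $\cS(r)$. On this event a ball of radius $X$ contains $O(A(1+X)^n)$ points of $\Lambda$ or of $\Lambda^*$.

\subsection{Step 2. Removing $\alpha$}
Let $\chi$ be the character of $\alpha$, and put
\[
F(x)=\sum_{v\equiv x\ (M)}\Phi(v/r)\overline{\beta(v)} .
\]
Throughout, $\lambda$ runs over $(\Z/M)^\times$. By homogeneity,
\[
\sum_{x\in\Lambda/M\Lambda}\alpha(x)F(x)=\sum_{x\in\Lambda/M\Lambda}\alpha(x)\avg_\lambda\chi(\lambda)F(\lambda x).
\]
The Cauchy--Schwarz inequality gives $|\cS'|^2\leq M^n\avg_\lambda\E'|R(\lambda)|$, where
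\[
R(\lambda)=\sum_{\substack{v,v'\in\Lambda\\v'\equiv\lambda v\ (M)}}\overline{\Phi(v/r)}\,\Phi(v'/r)\,\beta(v)\overline{\beta(v')} .
\]
It is therefore enough to prove that
\begin{equation}\label{goal}
\frac1M\sum_\lambda\E'|R(\lambda)|\lesssim\frac{N^n}{\tau^2}.
\end{equation}

\subsection{Step 3. Treating the exceptional $\lambda$}
Consider the plane lattice
\[
\fk_\lambda=\{(Nx,m):\ x,m\in\Z,\ m\equiv\lambda Nx\ (M)\},
\]
of covolume $B^2$. Let $\rho(\lambda)B$ be the length of its shortest nonzero vector, so that $\rho(\lambda)\leq2$. Call $\lambda$ \emph{exceptional} if $\rho(\lambda)<1/\Delta$ or $\rho(\bar\lambda)<1/\Delta$, and \emph{regular} otherwise.

A nonzero vector $(Nx,m)\in\fk_\lambda$ shorter than $B/\Delta$ has $|x|,|m|<M$, and hence $xm\neq0$. It lies in $\fk_\lambda$ for at most $\gcd(x,M)$ values of $\lambda$, and $\gcd(x,M)$ must divide $m$. So the number of exceptional $\lambda$ is
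\begin{equation}\label{few}
\ll\sum_{0<|x|<B/(N\Delta)}\frac B\Delta\ll\frac M{\Delta^2}.
\end{equation}

We have $\E'|R(\lambda)|\ll V(\lambda)+V(\bar\lambda)$, where
\[
V(\lambda)=\E'\sum_{\substack{v'\equiv\lambda v\ (M)\\|v|,|v'|\leq BT}}|\beta(v)|^2 .
\]
To bound $V(\lambda)$, let $k=(Nx,m)$ be a shortest vector of $\fk_\lambda$. Put $\rho=\rho(\lambda)$, $g=\gcd(m,N)$ and $d=N/g$. To a pair $(v,v')$ in the sum attach
\[
u=\frac{Nxv'-mv}{Mg}\in\Lambda,\qquad|u|\leq2\rho Td .
\]
Then $Mu\equiv-(m/g)v\ (d)$. So modulo $d$, the vector $v$ is a fixed unit times $u$. In particular, if $u=0$ and $\beta(v)\neq0$, then $d=1$.

Suppose that two pairs have the same $u$ and the same $v$ modulo $N$. Write their difference in a basis of $\Lambda$. Each of its $n$ coordinate pairs lies in $\fk_\lambda$ and is proportional to $k$, so it is an integer multiple of $k$. The difference is thus $(Nxw,mw)$ with $w\in\Lambda$ and $|w|\leq3T/\rho$. There are $O(A\tau\rho^{-n})$ such $w$. By homogeneity and \eqref{H2},
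\[
V(\lambda)\ll A\tau\rho^{-n}\Big(\Big(\frac Nd\Big)^n(\rho Td)^n+1_{d=1}N^n\Big)=A\tau^2N^n+1_{d=1}A\tau\Big(\frac N\rho\Big)^n .
\]

If $d=1$, then $k=N(x,m')$ with $m'\equiv\lambda x\ (M)$, and $(N/\rho)^n=B^n|(x,m')|^{-n}$. A given $(x,m')$ arises for at most $j=\gcd(x,M)$ values of $\lambda$, and $j\mid m'$. The sum of $(N/\rho)^n$ over these $\lambda$ is therefore at most
\[
B^n\sum_{j\mid M}j^{1-n}\sum_{\substack{z\in\Z^2\\0<|z|\leq2B}}|z|^{-n}\lesssim B^n=\frac{MN^n}\Xi .
\]
The exceptional set is stable under $\lambda\mapsto\bar\lambda$. So \eqref{few} and \eqref{params} give
\begin{equation}\label{exceptional}
\frac1M\sum_{\lambda\text{ exceptional}}\E'|R(\lambda)|\lesssim A\tau^2N^n\Big(\frac1{\Delta^2}+\frac1\Xi\Big)\ll\frac{N^n}{\tau^2}.
\end{equation}

\subsection{Step 4. Averaging over small primes}
Fix a regular $\lambda$ and a lattice with $\fm_1\geq1/H$. Put
\[
\cL=\{B^{-1}(v,v'):\ v,v'\in\Lambda,\ v'\equiv\lambda v\ (M)\}\subset\R^{2n}.
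\]
Let $\ell,\ell':\cL\to\Lambda/N\Lambda$ be the reductions of $v$ and of $v'$. They are surjective because $M$ and $N$ are coprime. Their kernels $\cK,\cK'$ have covolume $1$. We have $\cK=B^{-1}\fk_\lambda\otimes\Lambda$, and $\cK'$ is isometric to $B^{-1}\fk_{\bar\lambda}\otimes\Lambda$.

Fix a positively oriented reduced basis $k_i=(Nx_i,m_i)$, $i=1,2$, of $\fk_\lambda$. It depends only on $\lambda$, and
\begin{equation}\label{basis}
B/\Delta\leq|k_i|\ll B\Delta,\qquad x_1m_2-x_2m_1=M .
\end{equation}
An element of $\cK$ can be written as $\kappa=B^{-1}(k_1\otimes w_1+k_2\otimes w_2)$ with $w_i\in\Lambda$, and then
\begin{equation}\label{kappa}
|w_1|+|w_2|\ll\Delta|\kappa|,\qquad\ell'\kappa=m_1w_1+m_2w_2 .
\end{equation}
So a ball of radius $X$ contains $O(A_1(1+X)^{2n})$ points of $\cK$. The same is true of $\cK'$. It is also true of the dual of $\cK'$, since a plane lattice of covolume $1$ is isometric to its dual. In particular,
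\begin{equation}\label{box}
\sum_{z\in\cL,\ |z|\leq4T}|\beta(\ell'z)|^2\ll A_1\tau^2N^n\|\beta\|^2 .
\end{equation}

We can write
\[
R(\lambda)=\sum_{x\in\Lambda/N\Lambda}\beta(x)F_1(x),\qquad F_1(x)=\sum_{z\in\cL,\ \ell z=x}\Psi(z)\overline{\beta(\ell'z)},
\]
where $\Psi$ is supported in $|z|\leq2T$ and its derivatives of order $j$ are $O_j(T^j)$. Let $\cP$ be the set of primes in $(P,2P]$ that do not divide $N$. Since $N$ is large, $|\cP|\gg P/\log P$. If $\chi'$ is the character of $\beta$, then
\[
R(\lambda)=\sum_x\beta(x)\avg_{a\in\cP}\overline{\chi'(a)}F_1(\bar ax).
\]
The Cauchy--Schwarz inequality gives
\begin{equation}\label{second}
|R(\lambda)|^2\leq N^n\|\beta\|^2\avg_{a,b\in\cP}|C(a,b)|,
\end{equation}
where
\[
C(a,b)=\sum_{\substack{z,z'\in\cL\\az-bz'\in\cK}}\overline{\Psi(z)}\,\Psi(z')\,\beta(\ell'z)\overline{\beta(\ell'z')} .
\]

If $a=b$, each $z$ has $O(A_1\tau^2)$ partners $z'$. So \eqref{box} gives $C(a,a)\ll A_1^2\tau^4N^n\|\beta\|^2$.

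Now let $a\neq b$, and choose integers $a',b'$ with $aa'-bb'=1$. The vector $\kappa=az-bz'\in\cK$ has length at most $8PT$. For given $\kappa$, the solutions are
\[
z=a'\kappa+bw,\qquad z'=b'\kappa+aw,\qquad w\in\cL .
\]
The terms with $\kappa=0$ contribute
\[
\ll\sum_{0<|w|\leq2T/P}|\beta(\ell'w)|^2=\avg_{c\in\cP}\sum_{0<|w|\leq2T/P}|\beta(\ell'(cw))|^2 .
\]
Nonzero vectors of $\cL$ have length at least $1/(BH)$. So a nonzero vector of length at most $4T$ is divisible in $\cL$ by $O(\log M)$ primes. By \eqref{box}, these terms contribute $\lesssim A_1\tau^2N^n\|\beta\|^2/P$.

\subsection{Step 5. Reducing to twisted autocorrelations}
For $m\in\Lambda/N\Lambda$ and $\xi\in\Lambda^*/N\Lambda^*$, put
\begin{gather*}
\cA(\xi,m)=\frac1{N^n}\sum_xe\Big(\frac{\xi\cdot x}N\Big)\beta(x+m)\overline{\beta(x)},\\
\cM(m)=\frac1N\sum_y\gcd(m\cdot y,N)\,|\hat\beta(y)|^2 .
\end{gather*}
Multiplying $m$ by a unit does not change $\cM(m)$. The following lemma is proved in Section~\ref{lemmas}.

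\begin{lem}\label{ambiguity}
For all $\xi$ and $m$ we have $|\cA(\xi,m)|\ll N^\epsilon\|\beta\|^{3/2}\cM(m)^{1/4}$.
\end{lem}

Let $a\neq b$ and $\kappa\neq0$. By homogeneity,
\[
\beta(\ell'z)\overline{\beta(\ell'z')}=\chi'(b\bar a)\,f(\ell'w),\qquad f(x)=\beta(x+\bar ba'\ell'\kappa)\,\overline{\beta(x+\bar ab'\ell'\kappa)} .
\]
The two shifts differ by $\bar a\bar b\,\ell'\kappa$. The weight $\Psi_1(w)=\overline{\Psi(a'\kappa+bw)}\,\Psi(b'\kappa+aw)$ is supported in a ball of radius $2T/P$, and its derivatives of order $j$ are $O_j((PT)^j)$. Hence
\[
\sum_{\zeta\in\cK'^*}|\hat\Psi_1(\zeta)|\ll(T/P)^{2n}A_1(PT)^{2n}=A_1\tau^4 .
\]
Poisson summation over $\cK'$ gives
\[
\sum_{w\in\cL}\Psi_1(w)f(\ell'w)=\sum_{\zeta\in\cK'^*}\hat\Psi_1(\zeta)\sum_{w\in\cL/\cK'}e(\zeta\cdot w)f(\ell'w).
\]
Here $\ell'$ identifies $\cL/\cK'$ with $\Lambda/N\Lambda$, and $e(\zeta\cdot w)$ is a character of this group. So the inner sum has absolute value $N^n|\cA(\xi,\bar a\bar b\,\ell'\kappa)|$ for some $\xi$.

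We now collect the three types of terms, using Lemma~\ref{ambiguity} and \eqref{kappa}. For some $Y\asymp\Delta PT$ independent of $\lambda$ and $\Lambda$,
\begin{equation}\label{Cbound}
\avg_{a,b}\frac{|C(a,b)|}{N^n}\lesssim\frac{A_1^2\tau^4}P\|\beta\|^2+A_1\tau^4\sum_{w_1,w_2}\|\beta\|^{3/2}\cM(m_1w_1+m_2w_2)^{1/4}.
\end{equation}
The sum is over pairs $(w_1,w_2)\neq(0,0)$ of vectors of $\Lambda$ of length at most $Y$. There are $O(A^2Y^{2n})$ of these.

\subsection{Step 6. Averaging over $\lambda$}
The right side of \eqref{Cbound} depends on $\lambda$ only through $m_1$ and $m_2$. The next lemma, also proved in Section~\ref{lemmas}, says that their ratio is well spread modulo every divisor of $N$.

\begin{lem}\label{slopes}
For any integers $c_1,c_2$,
\[
\frac1M\sum_{\lambda\text{ regular}}\gcd(c_1m_1+c_2m_2,N)\lesssim\Delta^2\gcd(c_1,c_2,N).
\]
\end{lem}

Apply this with $c_i=w_i\cdot y$. One of the $w_i$ is nonzero, and there are $O(AY^n)$ choices for the other. So \eqref{H3} and \eqref{params} give
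\[
\frac1M\sum_{\lambda\text{ regular}}\E'\sum_{w_1,w_2}\cM(m_1w_1+m_2w_2)\lesssim\frac{\Delta^2AY^{2n}}N=\frac{\tau^4A^2Y^{2n}}N .
\]
By H\"older's inequality and $\E\|\beta\|^2\leq1$, the same average of the sum over $w_1,w_2$ in \eqref{Cbound} is
\[
\lesssim(A^2Y^{2n})^{3/4}\Big(\frac{\tau^4A^2Y^{2n}}N\Big)^{1/4}\ll A_1\tau^3P^{2n}N^{-1/4}.
\]

\subsection{Conclusion}
By \eqref{second}, \eqref{Cbound} and the Cauchy--Schwarz inequality,
\[
\Big(\frac1M\sum_{\lambda\text{ regular}}\E'|R(\lambda)|\Big)^2\lesssim N^{2n}A_1^2\tau^7\Big(\frac1P+\frac{P^{2n}}{N^{1/4}}\Big)\ll\frac{N^{2n}}{\tau^4},
\]
where the last step is \eqref{params}. Together with \eqref{exceptional}, this proves \eqref{goal}, and hence Theorem~\ref{bilinear}.\qed

\section{The Proofs of Lemmas \ref{ambiguity} and \ref{slopes}}\label{lemmas}

\begin{proof}[Proof of Lemma~\ref{ambiguity}]
Define unitary operators by
\[
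(\mathsf T(\xi,m)\beta)(x)=e(\xi\cdot x/N)\beta(x+m),
\]
so that $\cA(\xi,m)=\langle\mathsf T(\xi,m)\beta,\beta\rangle$. Substituting $\mu x$ for $x$ shows that $\cA(\xi,m)=\cA(\mu\xi,\bar\mu m)$ for every $\mu\in(\Z/N)^\times$. Also $\mathsf T(\xi',m')^{-1}\mathsf T(\xi,m)$ is $\mathsf T(\xi-\xi',m-m')$ times a scalar of modulus $1$. Hence
\begin{align*}
|\cA(\xi,m)|^2&\leq\|\beta\|^2\,\Big\|\avg_\mu\mathsf T(\mu\xi,\bar\mu m)\beta\Big\|^2\\
&\leq\|\beta\|^2\avg_{\mu,\mu'}\big|\cA\big((\mu-\mu')\xi,(\bar\mu-\bar\mu')m\big)\big| .
\end{align*}

We count the solutions in units of
\[
\mu_1+\mu_2\equiv\mu_3+\mu_4,\qquad\bar\mu_1+\bar\mu_2\equiv\bar\mu_3+\bar\mu_4\pmod N .
\]
They satisfy $(\mu_1+\mu_2)(\mu_3-\mu_1)(\mu_3-\mu_2)\equiv0$. The three factors determine the solution up to two choices. The number of triples modulo $N$ with product zero is at most $d_3(N)N^2$. So there are $O(N^{2+\epsilon})$ solutions, and the Cauchy--Schwarz inequality gives
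\begin{equation}\label{plane}
|\cA(\xi,m)|^4\ll N^\epsilon\|\beta\|^4\avg_{i,j\bmod N}|\cA(i\xi,jm)|^2 .
\end{equation}

For $c\in\Z/N$ put $\nu(c)=\sum_{m\cdot y\equiv c}|\hat\beta(y)|^2$, so that $\sum_c\nu(c)=\|\beta\|^2$. We have
\[
\cA(i\xi,jm)=\sum_ye(jm\cdot y/N)\,\hat\beta(y)\overline{\hat\beta(y+i\xi)} .
\]
Parseval's identity in $j$ and the Cauchy--Schwarz inequality give
\[
\avg_j|\cA(i\xi,jm)|^2\leq\sum_c\nu(c)\,\nu(c+i\,m\cdot\xi)\leq\|\beta\|^2\max_c\nu(c).
\]
Since $|\hat\beta|$ is invariant under units, $\nu$ is constant on the classes $c$ with $\gcd(c,N)=d$. There are $\gg N^{1-\epsilon}/d$ such classes. As $\cM(m)=N^{-1}\sum_c\gcd(c,N)\nu(c)$, we get $\max_c\nu(c)\ll N^\epsilon\cM(m)$. Inserting this in \eqref{plane} proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{slopes}]
Let $d\mid N$. Put $d_1=\gcd(c_1,c_2,d)$, $d'=d/d_1$ and $c'=(c_1,c_2)/d_1$. Write $x=(x_1,x_2)$ and $m=(m_1,m_2)$. It is enough to show that the number of regular $\lambda$ with $c'\cdot m\equiv0\ (d')$ is $\lesssim\Delta^2M/d'$, since we may then multiply by $d$ and sum over $d\mid N$.

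The pair $(x,m)$ determines $\fk_\lambda$, and hence $\lambda$. By \eqref{basis}, we have $0<|x|\ll\Delta B/N$ and $|m|\ll\Delta B$. Fix $x$, and put $g=\gcd(x_1,x_2)$, which divides $M$. The solutions of $x_1m_2-x_2m_1=M$ have the form $m=m^0+jx/g$, where $j$ lies in an interval of length $O(g\Delta B/|x|)$.

Suppose that one such $m$ satisfies $c'\cdot m\equiv0\ (d')$. The vectors $x/g$ and $m$ have determinant $M/g$, which is prime to $N$. If a prime $p\mid d'$ divided $c'\cdot x/g$, it would therefore divide both entries of $c'$, which is impossible. So $c'\cdot x/g$ is a unit modulo $d'$, and the admissible $j$ lie in a single class modulo $d'$. The number of $\lambda$ is thus
\[
\ll\sum_x\Big(1+\frac{g\Delta B}{|x|d'}\Big)\ll\frac{\Delta^2B^2}{N^2}+\sum_{g\mid M}\frac{\Delta B}{d'}\cdot\frac{\Delta B}{Ng}\lesssim\frac{\Delta^2M}{d'},
\]
because $B^2=MN$ and $d'\leq N$.
\end{proof}

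\section{The Proof of Proposition \ref{mean}}\label{meanproof}

Put
\[
F(r)=\int_{[G]}|\varphi(g)|^2\sum_{\substack{0\neq u\in\Lambda_g\\u\bmod Q\in\mathcal E}}e^{-|u/r|^2}\,dg .
\]
The quantity to be bounded is $O(F(X))$. Let $\Phi_Q$ be the indicator function of the preimage of $\mathcal E$ in $\prod_{p\mid Q}\Z_p^n$, and let $s=1+\epsilon$. The function $F$ is nonnegative and increasing. So \eqref{unfold}, with the places dividing $Q$ taken together, gives
\[
F(X)\ll X^{ns}\,Z(s,W_\infty,W_\infty,e^{-|\cdot|^2})\,Z(s,W_Q,W_Q,\Phi_Q)\,L^Q(s,\pi\times\tilde\pi).
\]
The archimedean factor is $O(1)$ by Lemma~\ref{arch}(2). By Li's theorem \cite{Li} we have $L(1+\epsilon,\pi\times\tilde\pi)\lesssim1$. Removing the Euler factors at $Q$ costs at most $2^{n^2}$ for each prime, so $L^Q(s,\pi\times\tilde\pi)\lesssim1$.

It remains to bound the factor at $Q$. Let $p\mid Q$, and write $g_p=u\diag(t_1,\dots,t_n)k$ with $u\in U_n(\Q_p)$ and $k\in K_p$. On the support of the integrand we have $|t_n|_p\leq1$. The principal congruence subgroup is normal in $K_p$ and fixes $W_Q$, so we also have $|t_i/t_{i+1}|_p\leq|Q|_p^{-1}$. Thus $\prod_{p\mid Q}|\det g_p|_p\leq Q^{n^2}$ on the support. The integrand is nonnegative, so
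\[
Z(s,W_Q,W_Q,\Phi_Q)\leq Q^{n^2\epsilon}Z(1,W_Q,W_Q,\Phi_Q).
\]
By \eqref{iwasawa} and the invariance of the norm \eqref{norm},
\begin{align*}
Z(1,W_Q,W_Q,\Phi_Q)&=\|W_Q\|^2\iint\Phi_Q(ze_nk)|z|^n\,d^\times z\,dk\\
&=\|W_Q\|^2\,\frac{|\mathcal E|}{Q^n}\prod_{p\mid Q}(1-p^{-n})^{-1}.
\end{align*}
This proves the bound for $\Lambda_g$, after renaming $\epsilon$.

For $\Lambda_g^*$, substitute ${}^tg^{-1}$ for $g$ and apply the same argument to the form $\overline{\varphi({}^tg^{-1})}\in\pi$. Its Whittaker function is $W_\infty^*\otimes W_Q^*\otimes\bigotimes_{p\nmid Q}W_p^0$, and $\|W_Q^*\|=\|W_Q\|$. The proof for $\sigma$ is identical.\qed

\begin{thebibliography}{ELMV}

\bibitem[Be]{Be} J. Bernstein, \emph{$P$-invariant distributions on $\GL(N)$ and the classification of unitary representations of $\GL(N)$ (non-archimedean case)}, Lecture Notes in Math. 1041, Springer, 1984.

\bibitem[ELMV]{ELMV} M. Einsiedler, E. Lindenstrauss, P. Michel and A. Venkatesh, \emph{Distribution of periodic torus orbits and Duke's theorem for cubic fields}, Ann. of Math. 173 (2011).

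\bibitem[HaM]{HaM} G. Harcos and P. Michel, \emph{The subconvexity problem for Rankin--Selberg $L$-functions and equidistribution of Heegner points. II}, Invent. Math. 163 (2006).

\bibitem[HM]{HM} R. Holowinsky and R. Munshi, \emph{Level aspect subconvexity for Rankin--Selberg $L$-functions}, in Automorphic representations and $L$-functions, Tata Inst. Fund. Res., 2013.

\bibitem[HMN]{HMN} Y. Hu, P. Michel and P. Nelson, \emph{The subconvexity problem for Rankin--Selberg and triple product $L$-functions}, arXiv:2207.14449.

\bibitem[HN]{HN} Y. Hu and P. Nelson, \emph{Subconvex bounds for $U_{n+1}\times U_n$ in horizontal aspects}, preprint, 2023.

\bibitem[HY]{HY} P. Humphries and L. Yang, \emph{Rankin--Selberg subconvexity via spectral reciprocity}, arXiv:2606.11451.

\bibitem[J]{J} H. Jacquet, \emph{Archimedean Rankin--Selberg integrals}, Contemp. Math. 489 (2009).

\bibitem[JPSS]{JPSS} H. Jacquet, I. Piatetski-Shapiro and J. Shalika, \emph{Conducteur des repr\'esentations du groupe lin\'eaire}, Math. Ann. 256 (1981).

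\bibitem[JS]{JS} H. Jacquet and J. Shalika, \emph{On Euler products and the classification of automorphic representations. I}, Amer. J. Math. 103 (1981).

\bibitem[Ja]{Ja} S. Jana, \emph{The second moment of $\GL(n)\times\GL(n)$ Rankin--Selberg $L$-functions}, Forum Math. Sigma 10 (2022).

\bibitem[Ka]{Ka} I. K\'atai, \emph{A remark on a theorem of H. Daboussi}, Acta Math. Hungar. 47 (1986).

\bibitem[Kl]{Kl} H. D. Kloosterman, \emph{On the representation of numbers in the form $ax^2+by^2+cz^2+dt^2$}, Acta Math. 49 (1927).

\bibitem[KMV]{KMV} E. Kowalski, P. Michel and J. VanderKam, \emph{Rankin--Selberg $L$-functions in the level aspect}, Duke Math. J. 114 (2002).

\bibitem[KMS]{KMS} S. Kumar, R. Munshi and S. K. Singh, \emph{Sub-convexity bound for $\GL(3)\times\GL(2)$ $L$-functions: hybrid level aspect}, Algebra Number Theory 18 (2024).

\bibitem[KR]{KR} P. Kurlberg and Z. Rudnick, \emph{Hecke theory and equidistribution for the quantization of linear maps of the torus}, Duke Math. J. 103 (2000).

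\bibitem[Li]{Li} Xiannan Li, \emph{Upper bounds on $L$-functions at the edge of the critical strip}, Int. Math. Res. Not. (2010).

\bibitem[LRS]{LRS} W. Luo, Z. Rudnick and P. Sarnak, \emph{On the generalized Ramanujan conjecture for $\GL(n)$}, Proc. Sympos. Pure Math. 66, Part 2 (1999).

\bibitem[Ma]{Ma} N. Matringe, \emph{Essential Whittaker functions for $\GL(n)$}, Doc. Math. 18 (2013).

\bibitem[Mic]{Mic} P. Michel, \emph{The subconvexity problem for Rankin--Selberg $L$-functions and equidistribution of Heegner points}, Ann. of Math. 160 (2004).

\bibitem[MV]{MV} P. Michel and A. Venkatesh, \emph{The subconvexity problem for $\GL_2$}, Publ. Math. IH\'ES 111 (2010).

\bibitem[Mi]{Mi} M. Miyauchi, \emph{Whittaker functions associated to newforms for $\GL(n)$ over $p$-adic fields}, J. Math. Soc. Japan 66 (2014).

\bibitem[MS]{MS} W. M\"uller and B. Speh, \emph{Absolute convergence of the spectral side of the Arthur trace formula for $\GL_n$}, Geom. Funct. Anal. 14 (2004).

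\bibitem[N]{N} P. Nelson, \emph{Bounds for standard $L$-functions}, arXiv:2109.15230.

\bibitem[NT]{NT} J. Newton and J. Thorne, \emph{Symmetric power functoriality for holomorphic modular forms}, I and II, Publ. Math. IH\'ES 134 (2021).

\bibitem[V]{V} A. Venkatesh, \emph{Sparse equidistribution problems, period bounds and subconvexity}, Ann. of Math. 172 (2010).

\bibitem[Ya]{Ya} L. Yang, \emph{Symmetric spectral reciprocity for $\GL(2)$ and uniform subconvexity}, arXiv:2607.04476.

\bibitem[Ye]{Ye} Z. Ye, \emph{The second moment of Rankin--Selberg $L$-function and hybrid subconvexity bound}, arXiv preprint, April 2014.

\end{thebibliography}

\end{document}
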